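\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newI left out the rest of the preamble above by mistake; the complete paper follows.

\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
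\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tF}{\widetilde F}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}

\title[DAHA of rank 1 and the bispectral problem]
{Double affine Hecke algebras of rank 1 and the bispectral problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the bispectral problem on the Askey-Wilson lattice for
operators of arbitrary order. Let $q$ be a nonzero number which is not
a root of unity, and let $L$ be a $q$-difference operator with rational
coefficients, invariant under $z\mapsto z^{-1}$. Suppose that a family
of eigenfunctions of $L$ satisfies a difference equation in the spectral
parameter, with an invariant eigenvalue $\theta(z)$. We prove that, after
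a change of variable and gauge, $L$ and $\theta$ are endomorphisms of a
one-sided ideal in the spherical double affine Hecke algebra of type
$C^\vee C_1$, or in one of four degenerations of it. Moreover, $L$ is a
Darboux transform of a polynomial in one of the operators $Y_\gamma$,
$\gamma\in\QQ$, which we construct in these algebras. The converse also
holds. As an application we answer Krall's question on this lattice:
orthogonal polynomials in $z+z^{-1}$ which are eigenfunctions of a
$q$-difference operator of any order are Darboux transforms of
Askey-Wilson polynomials.
\end{abstract}

\maketitle

\section*{Introduction}

The Askey-Wilson polynomials $p_k(x;a_1,a_2,a_3,a_4;q)$, where
$x=z+z^{-1}$, satisfy two difference equations, one in $z$ and one in the
degree $k$ \cite{AW}. The two operators behind these equations generate the
spherical subalgebra $eHe$ of the double affine Hecke algebra (DAHA) of
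type $C^\vee C_1$ \cite{Zh,NS,Ko}. Oblomkov \cite{Ob} showed that $eHe$
quantizes an affine cubic surface, and that generically its formal
deformations all come from varying $a_i$ and $q$ (see \cite{Gr} for
higher rank). He proposed this as a partial explanation of why the theory
has no further parameters. Deformation theory, however, sees only the
algebras which are close to $eHe$.

The global form of the question is the bispectral problem of Duistermaat
and Gr\"unbaum \cite{DG}: describe all systems
\begin{equation}\label{bisp}
L\psi(z,w)=f(w)\psi(z,w),\qquad \Lambda\psi(z,w)=\theta(z)\psi(z,w),
\end{equation}
in which $L$ is an operator in $z$ and $\Lambda$ is an operator in $w$.
For difference operators of order two it leads to the Askey-Wilson
family \cite{Le,GH,Is,VZ}. In higher order many examples have been built
by Darboux transformations \cite{HI,Il,OS}. To our knowledge there has
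been no classification, even when one of the two equations is a
three-term recurrence. For differential operators, the classification
theorems of \cite{DG,Wi,Ho} restrict the order of $L$ or the rank of
the family $\psi$.

Here we classify the systems (\ref{bisp}) on the Askey-Wilson lattice,
that is, those in which $L$ and $\theta$ are invariant under
$z\mapsto z^{-1}$. We put no restriction on the orders of $L$ and
$\Lambda$ or on the rank, and we assume no symmetry in $w$. Every such
system turns out to come from the DAHA or from a degeneration of it.

In Section 1 we define algebras $S(a_1,\dots,a_n)$ of $q$-difference
operators for all $n\ge0$. For $n=4$ this is $eHe$. For each rational
number $\gamma=i/b$ we construct an operator $Y_\gamma\in S$ of order
$2b$. When $n\le4$, $Y_0$ is the Askey-Wilson operator. When $n=4$, the
translates of $x$ under the modular group which have positive order are
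among the $Y_\gamma$, up to normalization.

In Section 2 we state the classification, Theorem~\ref{main}, and prove
that the operators in it are bispectral. The answer involves an algebra
$S$ with $n\le4$, a number $\gamma$, and a left ideal of $S$. The ideal
accounts for Darboux transformations. That automorphisms and ideals of an
algebra produce bispectral operators is an idea of \cite{BHY,BW}; our
theorem says that on this lattice nothing else does. We do not
parametrize the ideals. We also do not treat differential operators, or
systems with no symmetry on either side.

Sections 3--5 contain the proof of the other implication. As in
\cite{Wi,BHY,CY}, we study the algebra generated by $L$ and $\theta$
through its two realizations, in $z$ and in $w$. In Section 3 we compare
them inside one skew field. This shows that the leading term of $L$ is
essentially a power of an operator $\alpha(z)T$, where $T$ is the shift.
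Section 4 explains the number four. Because $L$ preserves a lattice in a
certain module, the divisor of $\alpha$ on $\CC^*/q^\ZZ$ has, in a
suitable gauge, at most simple poles, located at the four points of order
dividing two. The zeros give the parameters $a_j$, and we show that
$S(a_1,\dots,a_n)$ preserves a lattice in the same module. In Section 5
we prove that $n\le4$ and obtain the Darboux transformation and the ideal
from this lattice.

In Section 6 we turn to orthogonal polynomials. Krall \cite{Kr} asked
which of them are eigenfunctions of differential operators of higher
order (see \cite{KL} for the Jacobi case). For $q$-difference operators
on the Askey-Wilson lattice, we prove that the orthogonality functional
must be a rational modification of an Askey-Wilson functional. Large
families of examples of this kind were found by Iliev \cite{Il}.

\section{Difference operators and the Askey-Wilson algebra}

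\subsection{Difference operators}
Throughout, $q\in\CC^*$ is not a root of unity. Let
$\cD=\cD_q=\CC(z)[T^{\pm1}]$, where $Tz=qzT$. This is a simple principal
left and right ideal domain. It acts on $\CC(z)$, and a nonzero operator
has finite dimensional kernel there. Let $\iota$ be the involution of
$\cD$ which inverts $z$ and $T$, and put
$$\cA=\cD^\iota,\qquad x=z+z^{-1}.$$
Then $\cD=\cA\oplus(z-z^{-1})\cA=\CC(z)\otimes_{\CC(x)}\cA$.

The products of at most $r$ elements of a fixed finite subset of $\cD$
involve $O(r)$ powers of $T$. Their coefficients have a common
denominator and numerators of degree $O(r^2)$. Thus $\cD$ contains no
free algebra on two generators, and so every subalgebra of $\cD$ is an
Ore domain. We write $\Frac$ for the skew field of fractions. We have
$\Frac\cA=(\Frac\cD)^\iota$.

Let $\widehat\cD=\CC(z)((T^{-1}))$. For a nonzero element
$M=\sum_{j\le N}m_jT^j$ with $m_N\ne0$ we put $\deg M=N$ and call
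$\sigma(M)=m_NT^N$ the {\it symbol} of $M$. An element of $\cA$ of
degree $N$ has order $2N$, and $m_{-j}(z)=m_j(z^{-1})$.

\begin{lem}\label{basic}
\begin{enumerate}
\item Every endomorphism of a finitely generated torsion left or right
$\cD$-module is algebraic over $\CC$.
\item If $L_1,L_2\in\cA\setminus\CC$ are conjugate in $\Frac\cA$, then
$UL_1=L_2U$ for some nonzero $U\in\cA$.
\item If the symbol of $M\in\widehat\cD$ is a nonconstant function
$\chi(z)$, then $M\Omega=\Omega\chi$ for some $\Omega\in\widehat\cD$ with
symbol $1$.
\end{enumerate}
\end{lem}
\begin{proof}
{\it (1)} The module has finite dimension over $\CC(z)$. The
characteristic polynomial of the endomorphism is invariant under
$z\mapsto qz$, so it has constant coefficients.

{\it (2)} Let $uL_1=L_2u$, $u\ne0$. Right multiplication by $L_1$ is an
endomorphism of $(\cD u+\cD)/\cD$. By (1), $U=ur(L_1)$ lies in $\cD$ for
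a nonzero polynomial $r$.

{\it (3)} The coefficients of $\Omega=1+\sum_{j\ge1}T^{-j}\omega_j(z)$
are found recursively, dividing by $\chi(q^jz)-\chi(z)\neq0$ at step $j$.
\end{proof}

In the situation of (2) we call $L_1$ a {\it Darboux transform} of $L_2$.

Choose real numbers $\delta(z)<0$ and $\delta(T)$. Expand the
coefficients of $M\in\cD$ at $z=0$, and let $\delta(M)$ be the maximum of
$i\delta(z)+j\delta(T)$ over the monomials $z^iT^j$ which occur. We call
$\delta$ a {\it monomial degree}. It is additive on products.

\subsection{The algebras $S(a_1,\dots,a_n)$}
For $n\ge0$ and $a_1,\dots,a_n\in\CC^*$ put
$$
\pi(z)=\prod_{j=1}^n(1-a_jz),\qquad
A(z)=\frac{\pi(z)}{(1-z^2)(1-qz^2)},\qquad \tau=A(z)T.
$$

\begin{defi}
$S=S(a_1,\dots,a_n)$ is the subalgebra of $\cA$ generated by $x$ and the
operators
$$W_p=pA\,(T-1)+\iota\big(pA\,(T-1)\big),\qquad p\in\CC[z^{\pm1}].$$
\end{defi}

For $n=4$, $W_1$ is the Askey-Wilson operator, and $S$ is the algebra
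through which $eHe$ acts on $\CC[x]$ \cite{NS,Ko}. The cases $n<4$ are
obtained by setting some parameters equal to zero.

Let $s_1$ be the reflection $z\mapsto z^{-1}$, and let $s_0=Ts_1$. Put
$$
\partial_1=\frac1{1-z^2}(s_1-1),\qquad
\partial_0=\frac{\pi(z)}{1-qz^2}(s_0-1).
$$
Since $(1+s_1)(1-z^2)^{-1}=1-z^2\partial_1$, we have
\begin{equation}\label{Wd}
W_p=(1-z^2\partial_1)\,p\,\partial_0\quad\text{on $s_1$-invariant vectors.}
\end{equation}
In particular $S$ preserves $\CC[x]$.

\begin{prop}\label{pbw}
The elements of $S$ of degree $0$ are the nonzero elements of $\CC[x]$.
For $j\ge1$, the symbols of the elements of degree $j$ are the nonzero
elements of $\CC[z^{\pm1}]\tau^j$. The algebra $S$ is generated by $x$
and any one of the operators $W_{z^i}$, and $\cA=\CC(x)S$.
\end{prop}
\begin{proof}
Write $\partial_i=c_i(s_i-1)$. For a Laurent polynomial $p$ we have
$\partial_ip=s_i(p)\partial_i+\partial_i(p)$. Also
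$\partial_i^2=-(c_i+s_i(c_i))\partial_i$, and $c_i+s_i(c_i)$ is a Laurent
polynomial. So by (\ref{Wd}) each $M\in S$ acts on $\CC(x)$ as a left
$\CC[z^{\pm1}]$-combination of the words
$$1,\quad\partial_0,\quad\partial_1\partial_0,\quad
\partial_0\partial_1\partial_0,\quad\dots$$
On $\CC(x)$ these are difference operators. Each involves exactly one
shift absent from the earlier ones, namely $1,T,T^{-1},T^2,\dots$ in
turn. If $\deg M=j$, the longest word in $M$ is therefore
$(\partial_1\partial_0)^j$. Its term with $T^{-j}$ is
$(-z^{-2}\iota(\tau))^j$. Hence $\sigma(M)\in\CC[z^{\pm1}]\tau^j$.

Conversely, $z+z^{-1}$ and $qz+q^{-1}z^{-1}$ generate $\CC[z^{\pm1}]$.
So the symbols of the elements of $\CC[x]W_{z^i}\CC[x]$ fill
$\CC[z^{\pm1}]\tau$, and taking products we get all $j\ge1$. The last two
assertions follow by induction on the degree.
\end{proof}

\subsection{The operators $Y_\gamma$}
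Let $\gamma=i/b$ in lowest terms, $b>0$, and put $\gamma^*=4-n-\gamma$.

\begin{prop}\label{Y}
There is an element $Y_\gamma=\sum y_jT^j$ of $S$, unique up to an
additive constant, such that $\sigma(Y_\gamma)=z^i\tau^b$ and
\begin{equation}\label{newton}
\ord_0y_j\ge\gamma j,\qquad \ord_0y_{-j}\ge\gamma^*j
\qquad(0\le j\le b).
\end{equation}
For $j=b$ both inequalities are equalities.
\end{prop}
\begin{proof}
Write $y_jT^j=\mu_j\tau^j$ for $j\ge0$. Since $\ord_0A=0$ and
$\ord_\infty A=4-n$, condition (\ref{newton}) says that
$\mu_j=O(|z|^{\gamma j})$ both at $0$ and at $\infty$. Start with any
element having the required symbol, and correct
$\mu_{b-1},\dots,\mu_1$ in turn by Laurent polynomials, as
Proposition~\ref{pbw} allows. For $0<j<b$ we have $\gamma j\notin\ZZ$,
so exactly one correction works. It removes the terms with exponent
$<\gamma j$ in the expansion at $0$, and the terms with exponent
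$>\gamma j$ in the expansion at $\infty$. Finally subtract the polynomial
part of $\mu_0\in\CC(x)$.
\end{proof}

By (\ref{newton}), every monomial degree satisfies
\begin{equation}\label{convex}
\delta(Y_\gamma)\le\max\big(0,\ \delta(y_bT^b),\ \delta(y_{-b}T^{-b})\big).
\end{equation}
For an integer $i$ with $0\le i\le4-n$ we may take $Y_i=W_{z^i}$.

\section{Bispectral pairs}

Let $\cE=\CC(w)[V^{\pm1}]$, $Vw=q'wV$, be a second ring of difference
operators, where $q'\in\CC^*$ is not a root of unity. The opposite of such
a ring has the same form, so we let operators in $w$ act on the right.
We denote by $\delta_+$ and $\delta_-$ the degrees in $V$ and in $V^{-1}$.
They extend to $\Frac\cE$ and are invariant under conjugation. An element
of $\cE$ with $\delta_+\le0$ and $\delta_-\le0$ lies in $\CC(w)$.

\begin{defi}
Let $\theta\in\CC(x)\setminus\CC$ and $L\in\cA\setminus\CC(x)$. The pair
$(\theta,L)$ is {\it bispectral} if, for some $q'$, there are
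$f\in\CC(w)\setminus\CC$, $\Lambda\in\cE$, and a nonzero element $\psi$ of
a $(\cD,\cE)$-bimodule such that
$$L\psi=\psi f,\qquad \theta\psi=\psi\Lambda.$$
\end{defi}

The bimodule is arbitrary. It may consist, for instance, of meromorphic
functions of $(z,w)$ or of formal series.

\begin{lem}\label{crit}
The pair $(\theta,L)$ is bispectral if and only if the algebra $R$
generated by $\theta$ and $L$ has an embedding into some $\cE$ which sends
$L$ into $\CC(w)$.
\end{lem}
\begin{proof}
Let $\psi$ be given. If a nonzero element of $\cD$ killed $\psi$, then
$\cD\psi$ would be a torsion module with the endomorphism $f$. By
Lemma~\ref{basic}(1), a nonzero polynomial in $f$ would kill $\psi$. This
is impossible, since such a polynomial is invertible in $\cE$. In the same
way no nonzero element of $\cE$ kills $\psi$. So the rule $M\psi=\psi M'$
defines an embedding $M\mapsto M'$ of $R$ into $\cE$. For the converse,
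take $\psi=1\otimes1$ in $\Frac\cD\otimes_{\Frac R}\Frac\cE$.
\end{proof}

A {\it substitution} is a homomorphism $\cD_{q^{md}}\to\cD_q$, where
$m,d\ge1$, of the form
$$z\mapsto z^m,\qquad T\mapsto\rho(z)T^d,\qquad
\rho(z)\rho(q^{-d}z^{-1})=1.$$
It commutes with $\iota$. For $m=d=1$ we call it a {\it gauge
transformation}. By Lemma~\ref{crit}, substitutions preserve
bispectrality. Our main result is the following.

\begin{thm}\label{main}
A pair is bispectral if and only if it is the image under a substitution
of a pair $(\theta,L)$ with the following property. For some algebra
$S=S(a_1,\dots,a_n)$ with $n\le4$:
\begin{enumerate}
\item $\theta\in\CC[x]$, and there is a left ideal $I\subset S$ such that
$I\cap\CC[x]\ne0$, $I\theta\subset I$ and $IL\subset I$;
\item $L$ is a Darboux transform of $h(Y_\gamma)$ for some $\gamma\in\QQ$
and some polynomial $h$.
\end{enumerate}
\end{thm}

The necessity is proved in Section~\ref{sec:proof}.

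\begin{rema}
Such pairs arise from isomorphic left ideals $I$ and $I'$ of $S$. Write
$I=I'u$ with $u\in\Frac S$. If $\theta\in I\cap\CC[x]$ and
$h(Y_\gamma)\in I'$ are nonconstant, then $L=u^{-1}h(Y_\gamma)u$ satisfies
$IL\subset I$. Hence $L\in\theta^{-1}S\subset\cA$, and (1), (2) hold.
\end{rema}

\subsection{Proof of sufficiency}

\begin{prop}\label{dual}
If $n\le4$, then for every $\gamma\in\QQ$ there is an embedding of $S$
into some $\cE$ which sends $Y=Y_\gamma$ into $\CC(w)$.
\end{prop}
\begin{proof}
Define monomial degrees $\delta,\delta^*$ by
$$\delta(z)=\delta^*(z)=-1,\qquad\delta(T)=\gamma,\qquad
\delta^*(T)=-\gamma^*.$$
Since $\gamma+\gamma^*\ge0$, (\ref{newton}) gives
$\delta(Y)=\delta^*(Y)=0$. Put $w=z^iT^b$, and let $V$ be a monomial in
$z,T$ with $\delta(V)=1/b$. Expansion at $z=0$ embeds $\cD$ into
$\CC(w)((V^{-1}))$. The leading term of $Y$ there is a nonconstant
function $\chi(w)$. By Lemma~\ref{basic}(3), $\Omega^{-1}Y\Omega=\chi$ for
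some $\Omega$. We claim that for every $M\in S$ the series
$\Omega^{-1}M\Omega=\sum\mu_j(w)V^j$ is finite.

Suppose it is not. A relation $\sum c_{kl}Y^kMY^l=0$ gives
$\sum c_{kl}\chi(w)^k\chi(q'^jw)^l=0$ for infinitely many $j$. The
functions $\chi(q'^jw)$ are distinct, so all $c_{kl}$ vanish. Hence the
span $E_r$ of the elements $Y^kMY^l$, $0\le k,l<r$, has dimension $r^2$.

On the other hand, the elements of $E_r$ have degree $O(r)$, and satisfy
$\delta,\delta^*\le C$ with $C$ independent of $r$. If such an element has
symbol $p\tau^j$, these two bounds, applied to its terms with $T^j$ and
$T^{-j}$, show that all exponents in the Laurent polynomial $p$ lie within
$C$ of $\gamma j$. So $\dim E_r=O(r)$, a contradiction.
\end{proof}

Now let $(\theta,L)$ satisfy (1) and (2). Extend the embedding of
Proposition~\ref{dual} to $\Frac S=\Frac\cA$, and write $\cE I=\cE u$.
By (1), $u\theta u^{-1}$ and $uLu^{-1}$ lie in $\cE$. By (2), $uLu^{-1}$
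is conjugate to $h(\chi)$. So it has $\delta_\pm=0$ and lies in $\CC(w)$.
By Lemma~\ref{crit} the pair is bispectral.

\section{Two realizations of one skew field}

The first lemma describes the skew fields generated by a function and some
difference operators. It is proved in the Appendix.

\begin{lem}\label{galois}
Let $R\subset\cD$ be a subalgebra which contains a nonconstant function
and is not contained in $\CC(z)$. Then there are $z'=cz^m$ and
$T'=\rho(z)T^d$, with $m,d\ge1$, such that $\cD\cap\Frac R$ is either the
ring $\cG=\CC(z')[T'^{\pm1}]$ or the ring of invariants of the involution
of $\cG$ which inverts $z'$ and $T'$. If $R\subset\cA$, then the second
case holds, the involution is the restriction of $\iota$, and one can take
$c=1$.
\end{lem}

The second lemma is a version of the known fact that the divisors of the
quantum torus are toric (compare \cite{Ar,AC}). Let $\iota'$ be the
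involution of $\cE$ which inverts $w$ and $V$.

\begin{lem}\label{toric}
Let $\cB$ be $\cE$ or $\cE^{\iota'}$. Suppose that $\cB$ is embedded in
$\widehat\cD$ so that every nonzero $\rho(z)T^j$ is the symbol of an
element of $\Frac\cB$, and that $\deg f>0$ for some
$f\in\cB\cap\CC(w)$.
\begin{enumerate}
\item If $\cB=\cE^{\iota'}$, the embedding extends to $\cE$ with
$\deg w<0$. In both cases $\deg w\ne0$ and $q'=q^{\pm1}$.
\item The group of monomials $cw^iV^j$ is generated by scalars and two
monomials $z_1,t_1$ with $\sigma(z_1)=z$ and $\deg t_1=1$. The exponent
of $V$ in $z_1$ is $\pm\deg w$.
\item Expand the coefficients of a nonzero $M\in\cE$ at $w=0$ if
$\deg w<0$, and at $w=\infty$ otherwise. Then $\deg M$ is the largest
degree of a monomial of $M$, and $\sigma(M)$ is the sum of the symbols of
the monomials of that degree. In particular
$\sigma(M)\in\CC[z^{\pm1}]\,\sigma(t_1)^{\deg M}$.
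\end{enumerate}
\end{lem}
\begin{proof}
First let $\cB=\cE^{\iota'}$, and put $v=w+w^{-1}$. The valuation $-\deg$
is nontrivial on $\CC(v)$. So either $\deg v>0$, or $\deg(v-c)<0$ for some
$c\in\CC$. For $B=V^j+V^{-j}$ and $\lambda=q'^j$ we have
$$v^2B+Bv^2-(\lambda+\lambda^{-1})vBv+(\lambda-\lambda^{-1})^2B=0.$$
If $\deg(v-c)<0$, the leading terms give $c^2=\lambda+2+\lambda^{-1}$ for
all $j\ge1$, which is absurd. Thus $\deg v>0$.

Identify $w$ with the root $v^{-1}+v^{-3}+\cdots\in\widehat\cD$ of the
equation $w+w^{-1}=v$. Since $\cE=\CC(w)\otimes_{\CC(v)}\cB$, the
embedding extends to a map $\phi:\cE\to\widehat\cD$ of
$(\CC(w),\cB)$-bimodules. We have
$\phi(V^j)v=(\lambda w+\lambda^{-1}w^{-1})\phi(V^j)$. As $w$ is a power
series in $v^{-1}$, it follows that $\phi(V^j)w=\lambda w\,\phi(V^j)$. So
$\phi$ is also right $\CC(w)$-linear. The rings $\CC(w)$ and $\cB$
generate $\cE$, so $\phi$ is a homomorphism. It is injective because $\cE$
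is simple.

Now consider both cases. Choose generators $z_1,t_1$ of the monomials
modulo scalars with $\deg z_1=0$ and $\deg t_1\ge0$. Taking symbols in
$t_1z_1=q'^{\pm1}z_1t_1$, we find that $\deg t_1>0$ and
$\sigma(z_1)=cz^r$ with $r\ne0$. Hence the symbols of distinct monomials
are linearly independent. This proves the description of $\deg M$ and
$\sigma(M)$ for Laurent polynomials $M$ in $w,V$. Every element of
$\Frac\cE$ is a ratio of two of these, so the hypothesis on symbols forces
$\deg t_1=1$ and $r=\pm1$. This gives (2) and $q'=q^{\pm1}$. If
$\deg w=0$, then $\sigma(w)=cz^{\pm1}$ and $\deg f=0$, contrary to the
hypothesis. So $\deg w\neq 0$, the expansions in (3) converge in
$\widehat\cD$, and (3) follows.
\end{proof}

\section{Invariant lattices and the four parameters}

By an {\it orbit} we mean a coset of $q^\ZZ$ in $\CC^*$. The {\it total
order} of a rational function on an orbit is the sum of its orders at the
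points of the orbit. In this section we prove

\begin{prop}\label{lattice}
Let $K\supset\CC$ be a field and $\theta\in\CC[x]\setminus\CC$. Let $F$ be
an $\cA\otimes K$-module, and let $\Gamma\subset F$ be a free
$K[\theta]$-submodule of finite positive rank with
$F=\CC(\theta)\Gamma$. Suppose that $L\in\cA$ satisfies
$$L\Gamma\subset\Gamma,\qquad \sigma(L)=cz^s(\alpha T)^N,$$
where $N>0$ and $\alpha\in\CC(z)$. Then, after a gauge transformation:
\begin{enumerate}
\item there are $n\ge0$ and $a_1,\dots,a_n\in\CC^*$ such that $A$ and
$\alpha$ have the same total order on every orbit;
\item for any such parameters with $a_j^2\notin\{q,1,q^{-1},\dots\}$,
there is a nonzero $g\in\CC[\theta]$ with $gSg\Gamma\subset\Gamma$.
\end{enumerate}
If $L$ preserves $\CC[x]$, no gauge transformation is needed.
\end{prop}

\subsection{Local lattices}
Let $\tF=\cD\otimes_\cA F=F\oplus zF$. The reflection
$s_1=\iota\otimes1$ acts on $\tF$, and $F$ is its space of invariants.
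The module $\tF$ is torsion free over $K[\theta]$, hence over
$K[z^{\pm1}]$. So it embeds in the finite dimensional vector space
$K(z)\otimes_{K[z^{\pm1}]}\tF$, on which $T$ and $s_1$ act. Put
$$\Gamma_1=K[x]\Gamma,\qquad \tG=K[z^{\pm1}]\Gamma=\Gamma_1\oplus z\Gamma_1,$$
and choose a nonzero $g_0\in\CC[\theta]$ with $g_0\Gamma_1\subset\Gamma$.

For $\xi\in\CC^*$ let $\cO_\xi$ be the local ring of $K[z^{\pm1}]$ at
$\xi$, let $\fm$ be its maximal ideal, and let $\tG_\xi=\cO_\xi\tG$. We
have $T\tG_{q\xi}=\tG_\xi$ for all but finitely many $\xi$. Hence the
lattices
$$\Gamma^\pm_\xi=T^{\pm j}\,\tG_{q^{\pm j}\xi},\qquad j\gg0,$$
are independent of $j$. Their relative position is the usual measure of
the singularity of a difference equation on an orbit \cite{HC,Ra}. They
satisfy
$$T\Gamma^\pm_{q\xi}=\Gamma^\pm_\xi,\qquad
s_1\Gamma^\pm_\xi=\Gamma^\mp_{1/\xi}.$$

Call $\xi$ {\it special} if $\xi^2\in q^\ZZ$. There are four special
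orbits. They are represented by the fixed points $\pm1$ of $s_1$ and the
fixed points $\pm q^{-1/2}$ of $s_0$. A special point is fixed by a unique
reflection $s_\xi=T^js_1$, and $s_\xi\Gamma_\xi^+=\Gamma^-_\xi$. The local
parameter $\epsilon=(z-\xi)/(z+\xi)$ anticommutes with $s_\xi$.

Let $e(\xi)$ be the total order of $\alpha$ on the orbit of $\xi$.

\begin{lem}\label{local}
\begin{enumerate}
\item If $\xi$ is not special, then
$\fm^{e(\xi)}\Gamma^+_\xi\subset\Gamma^-_\xi$.
\item If $\xi$ is special, then $e(\xi)\ge-1$. If $e(\xi)\ge0$, the
inclusion in (1) holds. If $e(\xi)=-1$, then $\Gamma^+_\xi=\Gamma^-_\xi$,
and $s_\xi$ acts on $\Gamma^+_\xi/\fm\Gamma^+_\xi$ by a scalar
$\kappa(\xi)=\pm1$.
\end{enumerate}
\end{lem}
\begin{proof}
The assertions depend only on the orbit. Replace $\xi$ by $q^{-j}\xi$
with $j\gg0$, and then take a power $M=\sum m_jT^j$ of $L$ of very large
degree $J$. Put $\eta=q^J\xi$ and $e=e(\xi)$. Then
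$$
\tG_\xi=\Gamma^-_\xi,\qquad T^J\tG_\eta=\Gamma^+_\xi,\qquad
\ord_\xi m_J=e,\qquad g_0(\eta)\ne0,\qquad\eta\ne\pm1.
$$
Let $\phi\in\tG_\eta$. The function $x$ is unramified at $\eta$, and takes
the value $x(\eta)$ only at $\eta^{\pm1}$. By the Chinese remainder
theorem there is $\phi'\in g_0\Gamma_1$ which approximates $\phi$ at
$\eta$ to any given order, and vanishes to that order at the points
$q^j\xi\ne\eta^{\pm1}$, $|j|\le J$. Since $\phi'$ is $s_1$-invariant, it
approximates $s_1\phi$ at $\eta^{-1}$. We have
$M\phi'\in\Gamma\subset\tG_\xi$.

If $\xi$ is not special, $\eta^{-1}$ is not in the orbit of $\xi$. So
$m_JT^J\phi\in\tG_\xi$, which proves (1).

If $\xi$ is special, let $\eta^{-1}=q^j\xi$. Then
$m_JT^J\phi+m_jT^js_1\phi\in\tG_\xi$. Since $T^js_1T^{-J}=s_\xi$, the
operator $m_J+m_js_\xi$ maps $\Gamma^+_\xi$ into $\Gamma^-_\xi$. Composing
with $s_\xi$, we obtain an operator $us_\xi+u'$ which preserves
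$\Gamma^+_\xi$, where $u,u'\in\CC(z)$ and $\ord_\xi u=e$. Its commutator
and anticommutator with $\epsilon$ show that $\epsilon us_\xi$ and
$\epsilon u'$ preserve $\Gamma_\xi^+$. The square of $\epsilon us_\xi$ is
a function of order $2(e+1)$, so $e\ge-1$. On
$\Gamma^+_\xi/\fm\Gamma^+_\xi$ the operator $\epsilon us_\xi$ equals the
scalar $-(\epsilon u')(\xi)$. For $e=-1$ this proves the claim. For
$e\ge0$ this scalar has square zero. So $u'$ is regular at $\xi$, and
$us_\xi$ preserves $\Gamma^+_\xi$, which is the required inclusion.
\end{proof}

\subsection{Proof of Proposition~\ref{lattice}(1)}
For nonspecial $\xi$, Lemma~\ref{local} applied to $1/\xi$ gives
$\fm^{e(1/\xi)}\Gamma_\xi^-\subset\Gamma^+_\xi$. Together with the
inclusion for $\xi$, this shows that $e(\xi)+e(1/\xi)\ge0$.

A gauge transformation amounts to a new choice of the generator $T$ of
$\cD$. Take the generator $\rho_\zeta T$, where
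$$\rho_\zeta=\frac{z-\zeta}{q^{-1}z^{-1}-\zeta}.$$
This replaces $\alpha$ by $\alpha/\rho_\zeta$ and $s_0$ by
$\rho_\zeta s_0$. It multiplies $\Gamma^+_\xi$ by $\fm^l$, where
$l=\sum_{j\ge0}\ord_{q^j\xi}\rho_\zeta$. The function $\rho_\zeta$ equals
$1$ at every fixed point of $s_0$ other than $\zeta$. So the effect is as
follows.
\begin{itemize}
\item If $\zeta$ is not special, $e(\zeta)$ decreases by one and
$e(1/\zeta)$ increases by one.
\item If $\zeta=\pm1$, then $\Gamma^+_\zeta$ is multiplied by $\epsilon$,
so $\kappa(\zeta)$ changes sign.
\item If $q\zeta^2=1$, then $\rho_\zeta=-z/\zeta$, so $\kappa(\zeta)$
changes sign.
\end{itemize}
The other values of $e$ and $\kappa$ do not change. We can therefore
arrange that $e\ge0$ on all nonspecial orbits, and that $\kappa=1$
wherever it is defined.

If $L$ preserves $\CC[x]$, these conditions hold from the start. To see
this, apply Lemma~\ref{local} to $F\oplus(\CC(x)\otimes K)$ and its
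submodule $\Gamma\oplus K[x]$. On the second summand both local lattices
equal $\cO_\xi$.

Put $\nu(\xi)=e(\xi)+1$ for special $\xi$, and $\nu(\xi)=e(\xi)$
otherwise. Then $\nu\ge0$. The denominator of $A$ has one zero on each
special orbit. So (1) holds exactly when $\pi$ has $\nu(\xi)$ zeros on the
orbit of each $\xi$.

\subsection{Proof of Proposition~\ref{lattice}(2)}
For nonspecial $\xi$ put $\Gamma^0_\xi=0$. For special $\xi$ let
$\Gamma^0_\xi$ be the $\cO_\xi$-span of the $s_\xi$-invariant vectors
$\epsilon^{-1}(s_\xi-1)\phi$, $\phi\in\Gamma^+_\xi$. Using
$\Gamma^-_\xi$ instead gives the same span, so the family $\Gamma^0$ is
preserved by $T$ and $s_1$. Taking both $\phi$ and $\epsilon\phi$, we see
that $\Gamma^0_\xi\supset\Gamma^\pm_\xi$. Lemma~\ref{local} and the
condition $\kappa=1$ give, for every $\xi$,
\begin{equation}\label{incl}
\fm^{\nu(\xi)}(\Gamma^+_\xi+\Gamma^0_\xi)\subset\Gamma^-_\xi,\qquad
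\fm^{\nu(1/\xi)}(\Gamma^-_\xi+\Gamma^0_\xi)\subset\Gamma^+_\xi.
\end{equation}

Let $\nu^+(\xi)=\sum_{j\ge0}\ord_{q^j\xi}\pi$ and
$\nu^-(\xi)=\nu^+(1/\xi)$. Define
$$
\Delta_\xi=\fm^{\nu^+(\xi)}\Gamma^+_\xi+\fm^{\nu^-(\xi)}\Gamma^-_\xi+
\fm^{\nu^+(\xi)+\nu^-(\xi)}\Gamma^0_\xi,\qquad
\Delta=\tF\cap\bigcap_{\xi\in\CC^*}\Delta_\xi.
$$
Outside finitely many orbits $\Delta_\xi=\tG_\xi$. On any orbit, at the
points $\xi'=q^j\xi$ with $j\gg0$, we have $\nu^+(\xi')=0$ and
$\nu^-(\xi')=\nu(1/\xi)$. So (\ref{incl}) gives
$\Delta_{\xi'}=\Gamma^+_{\xi'}=\tG_{\xi'}$. The case $j\ll0$ is symmetric.
Thus $\Delta_\xi=\tG_\xi$ for all but finitely many $\xi$. Since
$\tF=\CC(\theta)\tG$, we have $\tG=\tF\cap\bigcap_\xi\tG_\xi$. Hence there
is a nonzero $g_1\in\CC[\theta]$ with $g_1\tG\subset\Delta$ and
$g_1\Delta\subset\tG$.

We claim that $\partial_0$ and $\partial_1$ preserve $\Delta$. We have
$\nu^+(\xi)=\ord_\xi\pi+\nu^+(q\xi)$ and $\nu^-(q\xi)\ge\nu^-(\xi)$.
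Therefore
$$s_1\Delta_{1/\xi}=\Delta_\xi,\qquad \pi T\Delta_{q\xi}\subset\Delta_\xi.$$
This shows that $\partial_i\Delta\subset\Delta_\xi$ if $s_i$ does not fix
$\xi$. If $s_i$ fixes $\xi$, the hypothesis on $a_j^2$ gives
$\nu^\pm(\xi)=0$, so $\Delta_\xi=\Gamma^0_\xi$. This lattice is spanned by
$s_i$-invariant vectors, so $(s_i-1)\Delta_\xi\subset\fm\Delta_\xi$. The
claim follows.

By (\ref{Wd}), $S$ preserves $\Delta\cap F$. Hence
$g_1Sg_1\Gamma\subset\tG\cap F=\Gamma_1$, and we can take $g=g_0g_1$.
\qed

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Let $(\theta,L)$ be bispectral. Let $R$ be as in Lemma~\ref{crit} and put
$Q=\Frac R$. We regard $Q$ as a subfield of both $\Frac\cD$ and
$\Frac\cE$; in the second, $L=f(w)$. Apply Lemma~\ref{galois} on both
sides, and replace $\cD$ and $\cE$ by the resulting subrings. On the first
side this is a substitution. We may then assume that
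$$Q=\Frac\cA=\Frac\cB,$$
where either $\cB=\cE$ (the {\it plain case}) or $\cB=\cE^{\iota'}$ (the
{\it symmetric case}).

\subsection{The symbol of $L$}\label{ss:symbol}
Lemma~\ref{toric} applies to $\cB\subset Q\subset\widehat\cD$. Inverting
$w$ and $V$ if necessary, we may assume that $b=\deg w$ is positive. Write
$t=\sigma(t_1)=\alpha T$. Then $\sigma(w)$ is a scalar multiple of
$z^it^b$, with $i$ prime to $b$. The function $f$ has a pole at
$w=\infty$, say of order $k$. So $L=\sum l_jT^j$ has degree $N=bk$, and
$\sigma(L)$ is a scalar multiple of $z^{ik}t^N$.

Since $\theta\in\cE$ and $\sigma(\theta)=\theta$, Lemma~\ref{toric}(3)
shows that $\theta\in\CC[x]$. Let $r$ be its degree in $x$. The monomials
$z_1^{\pm r}$ occur in $\theta\in\cE$, so
\begin{equation}\label{rb}
\delta_+(\theta)\ge rb,\qquad\delta_-(\theta)\ge rb.
\end{equation}

\subsection{The choice of parameters}\label{ss:param}
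Let $K=\CC(w)$ and $F=\CC(\theta)\cE\subset\Frac\cE$. Let $\theta$ act on
the left and $K$ on the right. By (\ref{rb}) and division with remainder,
$\cE$ is generated over $K[\theta]$ by the $V^j$ with
$-\delta_-(\theta)\le j<\delta_+(\theta)$. Comparing degrees in $V$ shows
that it is torsion free. So it is free of finite rank. Also
$L\cE\subset\cE$.

We check that $F$ is a left $\cA$-module. For $M\in\cA$, the bimodule
$\CC[\theta]M\CC[\theta]$ is finitely generated on the right, because
$\CC[z^{\pm1}]$ is finite over $\CC[\theta]$. So
$(\CC[\theta]M\cE+\cE)/\cE$ is a finitely generated torsion right
$\cE$-module. By Lemma~\ref{basic}(1) it is killed by a nonzero polynomial
in $\theta$. Thus $\cA\subset F$, and $\cA F=\cA\cE\subset F$.

Apply Proposition~\ref{lattice} with $\Gamma=\cE$, and make the gauge
transformation which it provides. The function $\beta=\alpha/A$ has total
order zero on each orbit. So it is a monomial times a product of factors
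$(1-cz)/(1-q^jcz)$. Multiplying $t_1$ by a monomial in $z_1$, we may assume
that
$$\beta(0)=1,\qquad\beta(\infty)=q^\varepsilon,\quad\varepsilon\in\ZZ.$$
Replacing one $a_j$ by $qa_j$ changes $\varepsilon$ by one. We multiply the
$a_j$ by large powers of $q$, so that Proposition~\ref{lattice}(2) applies,
and so that $\varepsilon$ is even if $n>0$. Then
\begin{equation}\label{gSg}
gSg\subset\cE\quad\text{for a nonzero }g\in\CC[\theta].
\end{equation}

Put $\gamma=i/b$, with $i$ computed for the new $t_1$, and $Y=Y_\gamma$.
For some $c\in\CC^*$ we have
$\sigma(L)=c\,\beta(z)\cdots\beta(q^{N-1}z)\,\sigma(Y^k)$. Therefore
\begin{equation}\label{ratio}
\frac{l_N}{(Y^k)_N}\Big|_{z=0}=c,\qquad
\frac{l_{-N}}{(Y^k)_{-N}}\Big|_{z=0}=cq^{\varepsilon N},
\end{equation}
where $(Y^k)_j$ is the coefficient of $T^j$. In particular
$\ord_0l_N=\gamma N$ and $\ord_0l_{-N}=\gamma^*N$.

\subsection{The inequality $n\le4$}\label{ss:four}
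By (\ref{rb}), Lemma~\ref{toric} also applies with the two sides exchanged,
to the embeddings of $\cA$ into $\CC(w)((V^{\mp1}))$. It shows that
$\delta_+$ and $\delta_-$ agree on $\cA$ with monomial degrees on $\cD$,
which we denote by the same letters. Since $\delta_\pm(L)=0$, we have
\begin{equation}\label{ends}
\delta_\pm(l_NT^N)\le0,\qquad\delta_\pm(l_{-N}T^{-N})\le0.
\end{equation}
The sum of the two left sides is $\delta_\pm(z)N(4-n)$, and
$\delta_\pm(z)<0$. Hence $n\le4$. From (\ref{convex}), (\ref{ratio}) and
(\ref{ends}) we also get
\begin{equation}\label{Yzero}
\delta_+(Y)\le0,\qquad\delta_-(Y)\le0.
\end{equation}

Let $w_1$ be the monomial in $z,T$ whose leading term in
$\CC(w)((V^{-1}))$ is $w$. By Lemma~\ref{toric}(3), $f$ is a Laurent
polynomial, and $f(w_1)$ is the sum of the monomials of $L$ with
$\delta_+=0$. The exponent of $T$ in $w_1$ is $\pm b'$, where
$b'=-\delta_+(z)=\delta_+(\theta)/r$. By (\ref{rb}), $b'\ge b$. Since
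$w_1^k$ occurs in $L$, we have $kb'\le N$. So $b'=b$.

In the symmetric case both $w_1^k$ and $w_1^{-k}$ occur in $L$. So
(\ref{ends}) holds with equality for $\delta_+$. Hence $n=4$, and
$\varepsilon$ is even.

In the plain case $f\in\CC[w]$. Otherwise positive and negative powers of
$w_1$ would both occur in $L$, and $\delta_-(L)=0$ would give
$\delta_-(w_1)=0$. Then $\delta_-$ would be a positive multiple of
$\delta_+$ on $\cD$, hence on $Q$. This is impossible because $V\in Q$.

\subsection{The Darboux transformation}\label{ss:darboux}
By (\ref{gSg}), the right $\cE$-module $Sg\cE$ lies in $g^{-1}\cE$. So it
equals $u\cE$ for some nonzero $u\in\Frac\cE$, and we may take
$\delta_+(u)=0$. Then $u^{-1}Su\subset\cE$. By (\ref{Yzero}), the element
$\chi=u^{-1}Yu$ lies in $\CC(w)$. It equals the leading term of $Y$ in
$\CC(w)((V^{-1}))$. Since $\deg Y=b=b'$, it has the form
$$\chi=\chi_1w+\chi_0+\chi_{-1}w^{-1}.$$
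Write $f=\sum f_jw^j$, and compare the coefficients of $w_1^{\pm k}$ in $L$
and in $Y^k$. By (\ref{ratio}) and (\ref{ends}),
\begin{equation}\label{coeffs}
f_k=c_+\chi_1^k,\qquad f_{-k}=c_-\chi_{-1}^k,\qquad
\{c_+,c_-\}=\{c,cq^{\varepsilon bk}\}.
\end{equation}
In particular $\chi_1\ne0$.

In the plain case $\chi_{-1}=0$, so $f=h(\chi)$ for a polynomial $h$. Also
$u\in Q$.

In the symmetric case $\iota'$ fixes $Q$, so it preserves $Sg\cE$. Thus
$\iota'(u)=u\rho(w)V^j$ for some $\rho$ and $j$. This gives
$\chi(w^{-1})=\chi(q'^{-j}w)$, that is, $\chi_1=q'^j\chi_{-1}$. Since
$f_k=f_{-k}$ and $q'=q^{\pm1}$, it follows from (\ref{coeffs}) that
$j=\pm\varepsilon b$. So $j$ is even. Replace $u$ by $uV^{j/2}$, and $\chi$
accordingly. Now $\iota'(u)\in u\CC(w)$ and $\chi(w^{-1})=\chi(w)$. So
again $f=h(\chi)$ for a polynomial $h$. One of the elements $u+\iota'(u)$
and $uw+\iota'(uw)$ is nonzero. It lies in $Q\cap u\CC(w)$, and we take it
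as the new $u$.

In both cases we have found $u\in Q$ with $Sg\cE=u\cE$ and
$L=u^{-1}h(Y)u$. By Lemma~\ref{basic}(2), $L$ is a Darboux transform of
$h(Y)$.

\subsection{The ideal}
We claim that $\cA\cap u\cE u^{-1}=S$. The inclusion $\supset$ is known. By
Lemma~\ref{toric}(3), an element of $u\cE u^{-1}$ of degree $j$ has its
symbol in $\CC[z^{\pm1}](\alpha'T)^j$, where
$\alpha'T=\sigma(u)t\sigma(u)^{-1}$. Taking $W_1$, we see that $A/\alpha'$
is a Laurent polynomial. The functions $\alpha'$, $\alpha$ and $A$ have the
same total order on each orbit, so $A/\alpha'$ is a monomial. The claim now
follows from Proposition~\ref{pbw} by induction on the degree.

Let $I_0=\cA\cap u\cE$. It contains $g$, and $SI_0R\subset I_0$. Since
$gu\in\cE$, we have $I_0g\subset\cA\cap u\cE u^{-1}=S$. Thus $I=I_0g$ is a
left ideal of $S$. It contains $g^2$ and is preserved by right
multiplication by $\theta$ and by $g^{-1}Lg$. Conjugation by $g$ is a gauge
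transformation, and the pair $(\theta,g^{-1}Lg)$ satisfies (1) and (2).
Theorem~\ref{main} is proved. \qed

\begin{rema}
Let $n=4$, and let $\varphi:S'\to S$ be an isomorphism of two such
algebras, for example one coming from the action of the modular group
\cite{Ob}. Suppose that $L=\varphi(x)$ has positive degree. Then $(x,L)$ is
bispectral, with $f=w+w^{-1}$ and $S\subset\cE$. Here
$\tau\in\CC[z^{\pm1}]t$ and $z^it^b\in\CC[z^{\pm1}]\tau^b$, so we can take
$t=\tau$. The equalities in (\ref{ends}), together with $\delta_+(L)=0$,
give (\ref{newton}) for $L$. Hence $\varphi(x)=cY_\gamma+c'$.
\end{rema}

\section{Orthogonal polynomials}

A linear functional $\mu$ on $\CC[x]$ is {\it quasi-definite} if there are
monic polynomials $P_k$ of degree $k=0,1,\dots$ such that $\mu(P_jP_k)$
vanishes exactly for $j\ne k$. These polynomials satisfy a three-term
recurrence. For $g\in\CC[x]$ we write $g\mu$ for the functional
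$P\mapsto\mu(gP)$.

We use the following facts from \cite{AW}. The monic Askey-Wilson
polynomials with parameters $a_1,\dots,a_4\in\CC$ are eigenfunctions of
$W_1$. By their explicit recurrence and Favard's theorem, they are
orthogonal for a quasi-definite functional if none of the numbers $a_ia_j$
($i\ne j$) and $a_1a_2a_3a_4$ belongs to $\{q,1,q^{-1},\dots\}$.

\begin{thm}\label{krall}
Suppose that the orthogonal polynomials $P_k(z+z^{-1})$ of a
quasi-definite functional $\mu$ are eigenfunctions of an operator
$L\in\cD\setminus\CC$. Then there are Askey-Wilson polynomials $p_k$ with
base $q^d$, $d\in\ZZ\setminus\{0\}$, with parameters in $\CC$, and with a
quasi-definite functional $\mu_0$, such that:
\begin{enumerate}
\item $L$ is a Darboux transform of a polynomial in the corresponding
Askey-Wilson operator;
\item there are $U\in\cA$ and $s\in\ZZ$ such that $Up_k$ is a nonzero
multiple of $P_{k+s}$ for all large $k$;
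\item $g_1\mu=g_0\mu_0$ for some nonzero $g_0,g_1\in\CC[x]$.
\end{enumerate}
\end{thm}
\begin{proof}
The operator $L-\iota(L)$ kills $\CC[x]$, so $L\in\cA$. Expand
$L=z^j(\lambda(T)+O(z))$, where $\lambda$ is a nonzero Laurent polynomial.
Applying this to $P_k=z^{-k}+\cdots$ for large $k$, we get $j=0$. Hence
$LP_k=\lambda(q^{-k})P_k$ for all $k$. Since $L\notin\CC$, the polynomial
$\lambda$ is not constant.

We first show that $(x,L)$ is bispectral. Apply Lemma~\ref{basic}(3) in
$\CC(T)((z))$ to get $\Omega=1+\sum_{j\ge1}z^j\omega_j(T)$ with
$L\Omega=\Omega\lambda(T)$. Write
$\Omega^{-1}x\Omega=\sum_{j\ge-1}z^jx_j(T)$. Fix $l$. For large $k$, the
recursion which determines the first $l$ coefficients of $P_k$ is the
specialization at $T=q^{-k}$ of the recursion for the $\omega_j$. So $P_k$
and $\Omega z^{-k}$ agree modulo $z^{l-k}$. Therefore
$$xP_k\equiv\sum_{-1\le j<l-1}x_j(q^{-k})P_{k-j}\pmod{z^{l-k-1}}.$$
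By the three-term recurrence, $x_j(q^{-k})=0$ for $2\le j<l-1$ and all
large $k$. Hence $x_j=0$ for all $j\ge2$. Lemma~\ref{crit} now applies,
with $w=T$ and $V=z^{-1}$, and we have $\delta_\pm(x)\le1$.

Follow the proof in Section~\ref{sec:proof}. Since $\theta=x$, the ring
$\cG$ of Lemma~\ref{galois} is $\CC(z)[T^{\pm d}]$ for some $d\ge1$. We
rename $T^d$ as $T$ and $q^d$ as $q$. No gauge transformation is needed in
Subsection~\ref{ss:param}, because $L$ preserves $\CC[x]$. By (\ref{rb}),
$b=1$. By Subsection~\ref{ss:darboux}, $L$ is conjugate to $h(Y_i)$ for an
integer $i$. The coefficients of $L$ are regular at $0$, so (\ref{ratio})
gives $0\le i\le4-n$. Thus we may take $Y_i=W_{z^i}$. If $0<i<4-n$, then
$W_{z^i}$ vanishes modulo $z$, and $\lambda$ would be constant.

So $i=0$ or $i=4-n$. In the first case $Y_i$ is the Askey-Wilson operator
with base $q$ and parameters $a_1,\dots,a_n,0,\dots,0$. In the second case
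the coefficient of $T^{-1}$ in $Y_i$ is proportional to
$$\frac{\prod_j(1-a_j^{-1}z)}{(1-z^2)(1-q^{-1}z^2)}.$$
So $Y_i$ is a multiple of the Askey-Wilson operator with base $q^{-1}$ and
parameters $a_1^{-1},\dots,a_n^{-1},0,\dots,0$. We were free to multiply
the $a_j$ by large powers of $q$, so in both cases we may assume that
$\mu_0$ is quasi-definite. This proves (1).

By Lemma~\ref{basic}(2), $LU=Uh(Y_i)$ for a nonzero $U\in\cA$. By
Proposition~\ref{pbw}, $g_0U\in S$ for a nonzero $g_0\in\CC[x]$, of degree
$r_0$, say. For large $k$, the function $Up_k\in g_0^{-1}\CC[x]$ is an
eigenfunction of $L$ with lowest term $c_kz^{-k-s}$, where $c_k\ne0$ and
$s$ is fixed. Its eigenvalue is $\lambda(q^{-k-s})$. If $Up_k-c_kP_{k+s}$
were nonzero, its lowest term would give
$$\lambda(q^{-k'})=\lambda(q^{-k-s})\quad\text{for some } -r_0\le k'<k+s.$$
This is impossible for large $k$. Indeed, by Kronecker's theorem $\CC$ has
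an absolute value, possibly nonarchimedean, with $|q|\ne1$. If $\lambda_0$
is the constant term of $\lambda$, the sequence
$|\lambda(q^{-k})-\lambda_0|$ is then eventually strictly monotone. This
proves (2).

The algebra $S$ is generated by $x$ and $Y_i$, so its elements have banded
matrices in the basis $p_k$. Hence $\mu_0(g_0Up_k)=0$ for large $k$. By
(2), the functional $g_0\mu_0$ vanishes on all but finitely many $P_k$. So
it is a finite linear combination of the functionals $P_k\mu$. It is
nonzero because $\mu_0$ is quasi-definite. This proves (3).
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{galois}}
Let $f\in R$ be a nonconstant function, $Q=\Frac R$, and $\cB=Q\cap\cD$.
We write $M_j\in\CC(z)T^j$ for the homogeneous components of $M\in\cD$.

We first show that there is $j_0$ such that
\begin{equation}\label{split}
M_j+M_{-j}\in\cB\quad\text{for all }M\in\cB\text{ and }j>j_0.
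\end{equation}
The ring $\CC(f)\otimes\CC(f)$ acts on $\cD$ by left and right
multiplication, and preserves $\cB$. The annihilator of $\CC(z)T^j$ is the
maximal ideal corresponding to the curve
$$C_j=\{(f(z),f(q^jz))\}\subset\mathbb P^1\times\mathbb P^1.$$
By the Chinese remainder theorem, it is enough to show that for large $|j|$
the equality $C_j=C_{j'}$ implies $j'=\pm j$. Let $m_0$ and $m_\infty$ be
the ramification indices of $f$ at $0$ and $\infty$. At the point
$(f(0),f(0))$, the curve $C_j$ has a branch with tangent slope $q^{jm_0}$.
In particular $j'\ne0$. The branches of $C_{j'}$ at this point come from
$z=0$, from $z=\infty$, or from $z\in\CC^*$ with $f(z)=f(q^{j'}z)=f(0)$.
There are only finitely many pairs $(z,j')$ of the last kind. So for large
$|j|$ either $j'=j$ or $jm_0=-j'm_\infty$. The same argument at $\infty$
gives $j'=j$ or $jm_\infty=-j'm_0$. Hence $j'=\pm j$.

Next let $\cG\subset\cD$ be a graded subalgebra which contains $f$, is not
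concentrated in degree zero, and contains the inverses of its nonzero
homogeneous elements. Then $\cG=E[T'^{\pm1}]$, where $T'=\rho(z)T^d$ and
$E$ is a subfield of $\CC(z)$ preserved by $z\mapsto q^{\pm d}z$. By
L\"uroth's theorem $E=\CC(\phi)$. The finite set of critical points of
$\phi$ is preserved by $z\mapsto q^dz$, so it lies in $\{0,\infty\}$. Hence
$E=\CC(z^m)$.

Suppose that $\cB$ contains a nonzero homogeneous element $B$ of nonzero
degree. Then $B^{-1}\in\cB$. Applying (\ref{split}) to $MB^l$ for a
suitable $l$, we see that $\cB$ is graded. This gives the first case of the
lemma.

Now suppose that there is no such element. This is so if $R\subset\cA$.
Applying (\ref{split}) to the powers of an element of $\cB\setminus\CC(z)$,
we find elements $B=B_l+B_{-l}\in\cB$ with $B_{\pm l}\ne0$ and $l$
arbitrarily large. For $M\in\cB$ and $l\gg0$, (\ref{split}) applied to $MB$
gives
\begin{equation}\label{pair}
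M_jB_l+M_{-j}B_{-l}\in\cB\quad\text{for all }j.
\end{equation}
So $M_j=0$ if and only if $M_{-j}=0$, and the degrees in $T$ and in
$T^{-1}$ agree on $Q$. Let $\cG$ and $\cG'$ be the spans of the leading
terms of the elements of $Q$ in $\CC(z)((T^{-1}))$ and in $\CC(z)((T))$.
Both are the associated graded ring of $Q$ for this common degree. So there
is an isomorphism $\jmath:\cG\to\cG'$ taking one leading term to the other.
By (\ref{pair}), each $M_j$ lies in $\cG\cap\cG'$, and
$\jmath(M_j)=M_{-j}$. Hence $\cG=\cG'$, the map $\jmath$ is an involution,
and $\cB\subset\cG^\jmath$. If $R\subset\cA$, then $\jmath$ is the
restriction of $\iota$.

We claim that $\cB=\cG^\jmath$. Write $\cG=E[T'^{\pm1}]$ as above. Lift a
basis of $E$ over $\CC(f)$ to fractions with a common right denominator in
$\cB$. This shows that, in some degree, all nonzero homogeneous elements of
$\cG$ are symbols of elements of $\cB$. The degrees of the elements of
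$\cB$ form a semigroup which generates $d\ZZ$, so the same holds in all
large degrees. By (\ref{split}), $\cB$ contains $G+\jmath(G)$ for every
homogeneous $G\in\cG$ of large degree. For $M\in\cG^\jmath$ and nonzero $G$
of sufficiently large degree, $M(G+\jmath(G))$ is a sum of such elements.
So $M\in Q$, which proves the claim.

It remains to normalize $\jmath$. Put $p=q^{md}$. On $E$ the involution is
a fractional linear transformation of $z^m$ which conjugates multiplication
by $p$ to its inverse. So it inverts $z'=cz^m$ for a suitable $c$. The
element $T'\jmath(T')\in E$ is invariant under $z'\mapsto1/(pz')$.
Replacing $T'$ by $\rho(z')T'$ multiplies it by $\rho(z')\rho(1/(pz'))$.
Every nonzero invariant function has this form, since it is a constant
times a product of integer powers of functions
$(z'-\zeta)(1/(pz')-\zeta)$. So we can arrange that
$\jmath(T')=T'^{-1}$. \qed

\end{document}
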